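\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Fa}{\mathfrak a}
\newcommand{\Fb}{\mathfrak b}
\newcommand{\Fz}{\mathfrak z}
\newcommand{\CH}{\mathcal H}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CM}{\mathcal M}
\newcommand{\tG}{\widetilde G}
\newcommand{\tw}{\widetilde w}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\geom}{\mathrm{geom}}
\newcommand{\disc}{\mathrm{disc}}
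\newcommand{\elli}{\mathrm{ell}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{A local twisted trace formula for Whittaker induction of symmetric pairs: the spectral side}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish the spectral expansion of the truncated trace of a convolution operator on $L^2(H\backslash G,\eta)$, for the Whittaker induction of an arbitrary twisted $p$-adic symmetric pair. The pair need not be coregular or tempered. The expansion is a sum of integrals of weighted characters formed from scattering operators. Together with the geometric expansion of Beuzart-Plessis and Wan, it completes the local twisted trace formula for coregular pairs. We deduce a spectral formula for the geometric multiplicity of every elliptic tempered representation, which also holds for non-tempered pairs. The main tool is an operator made of Bernstein maps that approximates the geometric truncation in trace norm.
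\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a non-Archimedean local field of characteristic $0$, $G$ a connected reductive group over $F$, $H$ a unimodular subgroup and $\eta$ a smooth unitary character of $H(F)$. Put $X=H(F)\backslash G(F)$. A test function $f$ acts on $L^2(X,\eta)$ by an operator $R(f)$ with kernel
$$K_f(x,y)=\int_{H(F)}f(x^{-1}gy)\eta(g)\,dg.$$
This operator is rarely of trace class. One therefore introduces cutoff functions $\kappa_Y$ and studies
$$I_Y(f)=\int_X K_f(x,x)\kappa_Y(x)\,dx$$
as $Y\to\infty$. A local trace formula equates two asymptotic expansions of $I_Y(f)$, one indexed by conjugacy classes and the other by representations. When $X$ is a group, such a formula was proved by Arthur \cite{A91}, and in the presence of an automorphism by Waldspurger \cite{MW}.

Beuzart-Plessis and Wan \cite{BW} obtained the geometric expansion for Whittaker inductions of coregular symmetric pairs. This class contains the Galois pairs, $\mathrm{Sp}_{2n}\backslash\mathrm{GL}_{2n}$ and the Shalika models. On the spectral side they treat only those $f$ for which $R(f)$ has finite rank \cite[Proposition 5.1]{BW}, so that the continuous spectrum does not appear, and they leave the general expansion to future work. We prove that expansion here, without the coregularity assumption.

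Spectral expansions for strongly cuspidal functions or cusp forms were known for particular models, for example in \cite{Wal} and \cite{BP}. The local relative trace formula of \cite{DH} integrates a kernel on $G$ over $H\times H$ and concerns a different distribution.

\subsection{Main results}

\subsubsection{Whittaker induction of symmetric pairs}

We follow the conventions of \cite{BW} on twisted spaces. Let $(G,\tG)$ be a twisted space with an involution $\iota$, and let $\widetilde P=\widetilde MN$ be a $\iota$-split parabolic subspace. Let $H_0=(M^\iota)^0$, let $\widetilde H_0$ be a component of $\widetilde M^\iota$ having rational points, and put $H=H_0N$ and $\widetilde H=\widetilde H_0N$. We fix a smooth unitary twisted character $\eta$ of $\widetilde H(F)$. We require that its restriction $\xi$ to $N(F)$ have an open $M(F)$-orbit in the space of characters of $N(F)$. Symmetric varieties correspond to $P=G$.

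Test functions now live on $\tG(F)$, and $K_f$ is an integral over $\widetilde H(F)$. We assume that the split center $A_{\tG}$ is trivial. Remark \ref{rmk center} removes this assumption from Theorems \ref{thm spectral} and \ref{thm LTF}.

Fix a special maximal compact subgroup $K$ in good position relative to $M$, and a minimal $\iota$-split parabolic subgroup $P_0\subset\iota(P)$. They determine a Euclidean space $\Fa$, a root system with base $\Delta$ and Weyl group $W$, an automorphism $\theta$ of $\Fa$ preserving $\Delta$, and a height function $h:X\to\Fa$ (Section \ref{sec geometry}). For a $\theta$-orbit $O\subset\Delta$, let $\varpi_O$ be the sum of the fundamental weights $\varpi_\alpha$, $\alpha\in O$. For $Y\in\Fa^\theta$ we put $d(Y)=\min_{\alpha\in\Delta}\alpha(Y)$, and we let $\kappa_Y$ be the characteristic function of
$$\{x\in X\mid \varpi_O(h(x)-Y)\le 0\text{ for all }O\}.$$
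The cutoff of \cite{BW} gives the same $I_Y(f)$ up to a negligible error (Lemma \ref{lem compare}).

\subsubsection{The spectral expansion}

Each $\Theta\subset\Delta$ defines a subspace $\Fa_\Theta\subset\Fa$, a lattice $\Lambda_\Theta\subset\Fa_\Theta$, and a boundary degeneration $X_\Theta$, parabolically induced from a variety $X^\Theta$ for a Levi subgroup. Let $\CT_\Theta=i\Fa_\Theta^*/\Lambda_\Theta^\perp$ be the dual torus of $\Lambda_\Theta$. For $\lambda\in i\Fa_\Theta^*$, let $\Pi_{\Theta,\lambda}$ be the representation induced from the twist by $e^\lambda$ of the discrete spectrum of $X^\Theta/\Lambda_\Theta$. It is unitary and admissible, but not always tempered. As a space of functions on $X_\Theta$ it depends only on the image of $\lambda$ in $\CT_\Theta$. Restriction to $K$ realizes it on a space independent of $\lambda$.

Let $W(\Theta,\Omega)$ be the set of isomorphisms $\Fa_\Theta\to\Fa_\Omega$ induced by $W$, and put $W(\Theta)=W(\Theta,\Theta)$. To $w\in W(\Theta,\Omega)$ is attached a unitary scattering operator $S_w(\lambda):\Pi_{\Theta,\lambda}\to\Pi_{\Omega,w\lambda}$, real analytic in $\lambda$ (Section \ref{sec scattering}).

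Let $\widetilde W(\Theta)$ be the set of automorphisms $\tw=w\theta$ of $\Fa_\Theta$ with $w\in W(\theta\Theta,\Theta)$. If $\lambda$ lies in the fixed subgroup $\CT_\Theta^{\tw}$, then $S_wR(f)$ is a finite rank endomorphism of $\Pi_{\Theta,\lambda}$. The root hyperplanes divide $\Fb=\Fa_\Theta^{\tw}$ into chambers. For each chamber $c$, choose $w_c\in\bigcup_\Omega W(\Theta,\Omega)$ such that $w_cc$ is dominant, and let $Y_c\in\Fb$ be the projection of $w_c^{-1}Y$. Let $\epsilon_c(\nu)$ be the rational function obtained by integrating $e^{\nu}$ over the cone $\{u\in\Fb\mid\langle u,c\rangle\le0\}$. We shall see that the limit
$$\CM^Y_{\tw}(\lambda)=\lim_{\nu\to0,\ \nu\in i\Fb^*}\ \sum_c e^{\nu(Y_c)}\epsilon_c(\nu)\,S_{w_c}(\lambda)^{-1}S_{w_c}(\lambda+\nu)$$
exists. We give $\CT_\Theta^{\tw}$ the Haar measure that is locally dual to the measure on $\Fb$. It is the counting measure if $\Fb=0$.

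A \emph{quasi-polynomial} is a polynomial in $Y$ whose coefficients are bounded measurable functions, periodic under a rational lattice. Its \emph{polynomial part} is obtained by replacing the coefficients by their mean values.

\begin{thm}\label{thm spectral}
Let $f\in C_c^\infty(\tG(F))$. If $L^2(X,\eta)$ is tempered, $f$ may be any element of the Harish-Chandra Schwartz space $\mathcal C(\tG(F))$. Let $J^{\spec}_Y(f)$ be the spectral expression defined in \eqref{eq Jspec}. Then, for all $\epsilon_0,k>0$,
$$|I_Y(f)-J_Y^{\spec}(f)|\ll |Y|^{-k}\qquad\text{for }Y\in\Fa^\theta,\ d(Y)>\epsilon_0|Y|.$$
The function $Y\mapsto J_Y^{\spec}(f)$ is a quasi-polynomial, and its polynomial part is
\begin{equation}\label{eq main}
\sum_{[\Theta]}\frac1{|W(\Theta)|}\sum_{\tw\in\widetilde W(\Theta)}\frac1{|\det(1-\tw\mid\Fa_\Theta/\Fa_\Theta^{\tw})|}\int_{\CT_\Theta^{\tw}}\Tr\big(\CM^Y_{\tw}(\lambda)S_wR(f)\mid\Pi_{\Theta,\lambda}\big)\,d\lambda .
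\end{equation}
Here $[\Theta]$ runs over the classes of subsets of $\Delta$ for the relation $W(\Theta,\Omega)\neq\emptyset$.
\end{thm}

Formula \eqref{eq main} has the shape of Arthur's fine spectral expansions \cite{A82,A91}, with scattering operators in place of intertwining operators.

\subsubsection{The local trace formula for coregular pairs}

We say that we are in the \emph{coregular case} if the assumptions of \cite[\S6.1]{BW} hold. That is, $(\widetilde M,\widetilde H_0)$ is coregular and, if $P\neq G$, the group $H_0$ is the identity component of the stabilizer of $\xi$ in $M$. Let $J^{\geom}_Y(f)$ be the integral of weighted orbital integrals over the conjugacy classes of $\widetilde H_0$ that is denoted by $J_Y(f)$ in \cite[\S6.3]{BW}.

\begin{thm}\label{thm LTF}
In the coregular case, $J_Y^{\geom}(f)=J_Y^{\spec}(f)$ for every rational $Y\in\Fa^\theta$ and every $f\in C_c^\infty(\tG(F))$. If $(M,H_0)$ is tempered, this holds for all $f\in\mathcal C(\tG(F))$.
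\end{thm}

\subsubsection{Strongly cuspidal functions and geometric multiplicities}

The terms of \eqref{eq main} with $\Fa_\Theta^{\tw}=0$ form the discrete part of the formula:
$$J_{\disc}(f)=\sum_{[\Theta]}\frac1{|W(\Theta)|}\sum_{\substack{\tw\in\widetilde W(\Theta)\\ \Fa_\Theta^{\tw}=0}}\frac1{|\det(1-\tw)|}\sum_{\lambda\in\CT_\Theta^{\tw}}\Tr\big(S_wR(f)\mid\Pi_{\Theta,\lambda}\big).$$
This is a linear combination of twisted characters. If $A_G=1$, the term $\Theta=\Delta$ is the trace of $R(f)$ on the discrete spectrum of $X$. The other terms come from isolated points of the continuous spectrum.

In the coregular case, \cite[\S7.1]{BW} defines the geometric multiplicity $m_{\geom}$ of a quasi-character. It is an integral of regular germs over the elliptic classes of $\widetilde H_0$. Let $E_{\elli}(\tG)$ be the set of elliptic tempered triples $\tau$, with the twisted representations $\widetilde\pi_\tau$ and the positive constants $D(\tau)$ of \cite[\S2.8]{BW}.

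\begin{thm}\label{thm elliptic}
In the coregular case, for every strongly cuspidal $f\in C_c^\infty(\tG(F))$,
$$J_{\disc}(f)=\sum_{\tau\in E_{\elli}(\tG)}D(\tau)\,m_{\geom}(\widetilde\pi_\tau^\vee)\Tr\widetilde\pi_\tau(f).$$
The identity remains true if both sides are restricted to a given infinitesimal character.
\end{thm}

By the orthogonality of elliptic characters, this determines $m_{\geom}(\widetilde\pi_\tau^\vee)$ for every elliptic $\tau$. For instance, let $\tG=G$, let $\pi$ be square-integrable, and let $m_{L^2}(\sigma)$ be the multiplicity of $\sigma$ in the discrete spectrum of $X$. In terms of the elliptic pairing \cite{A93}, we get
\begin{equation}\label{eq index}
m_{\geom}(\pi^\vee)=\sum_\sigma m_{L^2}(\sigma)\langle\sigma,\pi\rangle_{\elli}+\big\langle\text{terms of $J_{\disc}$ with }\Theta\ne\Delta,\ \pi\big\rangle_{\elli}.
\end{equation}
If $X$ is tempered, the right side is $m_{L^2}(\pi)$, in agreement with \cite[Theorem 7.4]{BW}. In general, \eqref{eq index} says how non-tempered representations correct the multiplicity formula. In the group case, Theorem \ref{thm elliptic} corresponds to Arthur's orthogonality relations.

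\subsubsection{The truncation operator}

The proof of Theorem \ref{thm spectral} needs no estimates for truncated inner products of Eisenstein integrals. Let $\beta_\Omega:L^2(X_\Omega)\to L^2(X,\eta)$ be the Bernstein maps. In analogy with Arthur's global truncation operator \cite{A80}, we form
$$\widehat\kappa_Y=\sum_{\Omega\subset\Delta}(-1)^{|\Delta\setminus\Omega|}\,\beta_\Omega\,\one[\varpi_\alpha(h-Y)>0\text{ for all }\alpha\notin\Omega]\,\beta_\Omega^*.$$
We show that, on vectors of a fixed level, $\widehat\kappa_Y$ differs from the untwisted cutoff by an operator of exponentially small trace norm (Theorem \ref{thm truncation}). On the other hand, its action on the continuous spectrum can be computed exactly (Proposition \ref{prop MS}).

\subsection{Organization of the paper}

Section \ref{sec geometry} describes $X$ at infinity, and Section \ref{sec scattering} constructs the scattering operators. This theory is due to Sakellaridis and Venkatesh \cite{SV} for split groups and to Delorme \cite{Del} for symmetric varieties with trivial character. The regularity of the scattering operators in those cases is proved in \cite{DHS}. We follow the plan of \cite{SV} and give proofs, because we need characters and Whittaker induction over non-split groups, together with estimates in operator norm.

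Section \ref{sec truncation} studies the truncation operator. Theorem \ref{thm spectral} is proved in Section \ref{sec spectral}, and Theorems \ref{thm LTF} and \ref{thm elliptic} in Section \ref{sec applications}.

\section{Symmetric varieties at infinity}\label{sec geometry}

\subsection{Notation}

From now on a group and its $F$-points are denoted by the same letter. Logarithms are taken to the base $q$, the cardinality of the residue field. The letters $\epsilon,\delta$ denote small positive constants, and $\sigma(g)$ is a log-norm. We use the structure theory of \cite{HW}, as recalled in \cite[\S\S3.3, 3.4, 3.7]{BW}.

Write $P_0=M_0U_0$ with $M_0=P_0\cap\iota(P_0)$. Let $A_0$ be the maximal split and $\iota$-split central torus of $M_0$, and put $\Fa=X_*(A_0)\otimes\mathbb R$. The roots of $A_0$ in $G$ form a root system with base $\Delta$, and its Weyl group $W$ is realized in $G$.

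A subset $\Omega\subset\Delta$ determines a parabolic subgroup $Q_\Omega=L_\Omega U_\Omega\supset P_0$, with opposite $\overline Q_\Omega=L_\Omega\overline U_\Omega=\iota(Q_\Omega)$. We write $M=L_{\Delta_M}$. Let $A_\Omega\subset A_0$ be the subtorus killed by $\Omega$, and put $\Lambda_\Omega=X_*(A_\Omega)$ and $\Fa_\Omega=\Lambda_\Omega\otimes\mathbb R$. Let $\Fa_\Omega^+\subset\Fa_\Omega$ be the cone where the roots in $\Delta\setminus\Omega$ are positive. We embed $\Lambda_\Omega$ in $A_\Omega$ by evaluation at the inverse of a uniformizer.

Choose a $\iota$-stable maximal split torus $A_{\min}\supset A_0$, with Weyl group $W_G$. Choose $\gamma_0\in\tG$ normalizing $P_0$, $M_0$ and $A_{\min}$, and let $\theta$ be its adjoint action. It preserves $A_0$ and $\Delta$. Fix a rational inner product on $X_*(A_{\min})\otimes\mathbb R$ invariant under the finite group generated by $W_G$, $\iota$ and $\theta$, and use it to identify $\Fa$ with its dual. We write $u=u_\Omega+u^\Omega$ for the orthogonal decomposition $\Fa=\Fa_\Omega\oplus\Fa^\Omega$. The weights $\varpi_\alpha$ are defined by $u^\Delta=\sum_\alpha\varpi_\alpha(u)\alpha$.

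We shall use two consequences of the fact that simple roots are pairwise obtuse. First, write $u^\Delta=u_+-u_-$, where $u_+$ collects the terms with $\varpi_\alpha(u)>0$. Then
\begin{equation}\label{eq obtuse}
\langle u,u_+\rangle\ge|u_+|^2,\qquad-\langle u,u_-\rangle\ge|u_-|^2 .
\end{equation}
Second, if $d(Y)>0$ and $|u^\Omega|\le\delta d(Y)$, then
\begin{equation}\label{eq redundant}
\varpi_\alpha(u-Y)\le0\ \text{ for all }\alpha\notin\Omega\quad\Longrightarrow\quad\varpi_\alpha(u-Y)\le0\ \text{ for all }\alpha\in\Delta .
\end{equation}
Indeed, for $\alpha\in\Omega$ the weight $\varpi_\alpha$ is the sum of $\varpi_\alpha^\Omega$ and a nonnegative combination of the $\varpi_{\alpha'}$, $\alpha'\notin\Omega$, and $\varpi_\alpha^\Omega(Y)\gg d(Y)$. If $\Omega$ is $\theta$-stable, the same statement holds for the $\varpi_O$.

\subsection{Boundary degenerations}

Let $\mathbb S$ be the circle group with the discrete topology. The character $\eta$ defines an equivariant $\mathbb S$-bundle $\dot X\to X$. We regard $L^2(X,\eta)$ as a space of $\mathbb S$-equivariant functions on $\dot X$, and write it $L^2(X)$.

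Let $X^\Omega$ be the set of points of $X$ lying in the algebraic $L_\Omega$-orbit of the base point, and let $\dot X^\Omega$ be its preimage. There is a map $\log:X^\Omega\to\Fa_\Omega$ with $\chi(\log y)=\log|\chi(y)|$ for the rational characters $\chi$ of $L_\Omega$ trivial on $H\cap L_\Omega$. The quotient $X^\emptyset/A_0$ is compact.

The group $N$ fixes each $x\in X^\emptyset$, and acts on the fiber over $x$ by a character $\xi_x$. We have
\begin{equation}\label{eq generic}
\xi_x\text{ is nontrivial on }\exp\mathfrak g_{-\alpha}\text{ for every }\alpha\in\Delta\setminus\Delta_M .
\end{equation}
Indeed, $\xi_x$ is $M$-conjugate to $\xi$ and $x(P_0\cap M)$ is open in $xM$, so the $(P_0\cap M)$-orbit of $\xi_x$ is open. On the other hand, $\mathfrak g_{-\alpha}$ is stable under $P_0\cap M$ and not contained in $[\mathfrak n,\mathfrak n]$. Hence the characters trivial on it form a proper stable subspace.

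For inductive arguments we enlarge the class of spaces whenever $\tG$ plays no role. We allow any center, any $H_0$ between $(M^\iota)^0$ and $M^\iota$, any union $X$ of $G$-orbits in $(H\backslash G)(F)$, and any smooth equivariant $\mathbb S$-bundle satisfying \eqref{eq generic}. Since $H\cap L_\Omega=(H_0\cap L_\Omega)(N\cap L_\Omega)$, the pair $(L_\Omega,X^\Omega)$ is again in this class, with base $\Omega$.

Let $\overline U_\Omega$ act trivially on $\dot X^\Omega$, and put
$$\dot X_\Omega=\dot X^\Omega\times^{\overline Q_\Omega}G,\qquad X_\Omega=\dot X_\Omega/\mathbb S .$$
We write $[y,g]_\Omega$ or $[y,g]$ for its points. Thus $X_\Delta=X$. As $HQ_\Omega$ is open and $H\cap Q_\Omega=H\cap L_\Omega$, the rule
\begin{equation}\label{eq cell}
yu\longleftrightarrow[y,u],\qquad y\in\dot X^\Omega,\ u\in U_\Omega,
\end{equation}
is a $Q_\Omega$-equivariant bijection between open subsets of full measure of $\dot X$ and $\dot X_\Omega$. We normalize the invariant measure on $X_\Omega$ so that it preserves measures.

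The representation $L^2(X_\Omega)$ is unitarily induced from $L^2(X^\Omega)$. The torus $A_\Omega$ acts on $\dot X_\Omega$ by $a\cdot[y,g]=[ya,g]$. We denote by $T_a$ the resulting unitary operator on $L^2(X_\Omega)$. It is induced from the action of $a^{-1}\in L_\Omega$.

\subsection{The height function}

For $\alpha\in\Delta$, choose a character $\nu$ of $L_{\Delta\setminus\{\alpha\}}$ with $\iota\nu=-\nu$ that is a positive multiple of $\varpi_\alpha$. Let $V$ be the irreducible representation of $G$ of highest weight $2\nu$. Let $\varphi$ be the regular function on $G$ with $\varphi(\bar up)=\nu(p)$ for $\bar u\in\overline U_\emptyset$ and $p\in P_0$. The function $m\mapsto\varphi(\iota(m)^{-1}m)$ on $H_0\backslash M$ has weight $2\nu$. So the $M$-module $V_N$ has an $H_0$-fixed linear form, and $V$ has an $H$-fixed linear form $\ell$ that does not vanish on the highest weight line.

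For $y=Hl\in X^\Omega$, let $\ell_y^\Omega$ be the component of $\ell\circ l$ on the $A_0$-weights in $2\nu-\mathbb N\Omega$. It is $\overline U_\Omega$-invariant, so $[y,g]\mapsto\ell^\Omega_y\circ g$ is well defined on $X_\Omega$. Choose a $K$-invariant ultrametric norm on $V^*$, with values in $q^{\mathbb Z}\cup\{0\}$, for which the highest component of $\ell$ has norm $1$. We define $h:X_\Omega\to\Fa$ by
$$2\nu(h[y,g])=\log\|\ell_y^\Omega\circ g\|\qquad\text{for each }\alpha\in\Delta,$$
and by letting the component $h_\Delta[y,g]$ be $\log(yg)\in\Fa_\Delta$.

The function $h$ is $K$-invariant, takes values in a rational lattice, and satisfies
$$h(a\cdot x)=h(x)+a\quad(a\in\Lambda_\Omega),\qquad h_\Omega[y,k]=\log y\quad(k\in K),\qquad|h(xg)-h(x)|\ll\sigma(g).$$
The second identity holds because $\ell_y^\Omega$ has only a highest component when $\alpha\notin\Omega$.

Call $x\in\dot X^\emptyset$ \emph{$\Omega$-positive} if $\alpha(\log x)\ge0$ for all $\alpha\in\Omega$. For such $x$, no component of $\ell^\Omega_x$ is essentially larger than the highest one. Hence, for $b$ in a fixed compact set,
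\begin{equation}\label{eq height}
h[x,b]_\Omega=\log x+O(1).
\end{equation}
If $\Theta\subset\Omega$ and $\alpha(\log x)$ is large for all $\alpha\in\Omega\setminus\Theta$, then $\ell_x^\Omega-\ell_x^\Theta$ is much smaller than $\ell_x^\Theta$. The ultrametric inequality then gives
\begin{equation}\label{eq height2}
h[x,b]_\Omega=h[x,b]_\Theta .
\end{equation}

\subsection{Neighborhoods of infinity}

Fix a compact open subgroup $J\subset K$. All implied constants may depend on $J$. Put $\CH_\Omega=L^2(X_\Omega)^J$ and $\CH=\CH_\Delta$. For $x\in\dot X_\Omega$, let $\delta_x\in\CH_\Omega$ be the unit vector supported on $\mathbb SxJ$ and positive at $x$, or $0$ if there is none. Let $\CO_\Omega$ be the set of $J$-orbits in $X_\Omega$ for which it is nonzero. Up to phases, these vectors form an orthonormal basis of $\CH_\Omega$, and $T_a\delta_x=\delta_{a\cdot x}$.

\begin{prop}\label{prop infinity}
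\begin{enumerate}
\item[(i)] There is a compact set $B\subset G$ such that every orbit in $\CO_\Omega$ contains a point $[x,b]$ with $x$ $\Omega$-positive and $b\in B$.
\item[(ii)] Let $\Theta\subset\Omega$ and let $t$ be large. Then $[x,b]_\Theta\mapsto[x,b]_\Omega$ defines a bijection between the subsets of $\CO_\Theta$ and $\CO_\Omega$ on which $\alpha(h)>t$ for all $\alpha\in\Omega\setminus\Theta$. It preserves $h$, and $E\delta_{[x,b]_\Theta}=\delta_{[x,b]_\Omega}$ defines a unitary map $E$ between the corresponding subspaces. Any given Hecke operator of level $J$ commutes with $E$ once $t$ is large enough.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Since $G=\overline Q_\Omega K$, we may assume $\Omega=\Delta$. By $G=PK$ and the weak Cartan decomposition for $M$ (\cite{BO}, in the form recalled in \cite[\S3.5]{BW}), every point of $X$ is $xb$ with $x$ $\Delta_M$-positive and $b$ bounded. Suppose that $\alpha(\log x)$ is very negative for some $\alpha\notin\Delta_M$. By \eqref{eq generic} and the compactness of $X^\emptyset/A_0$, there is then $n\in\exp\mathfrak g_{-\alpha}$ with $\xi_x(n)\neq1$, so close to $1$ that $n\in bJb^{-1}$. Thus $\delta_{xb}=0$. For the orbits in $\CO_\Delta$, all the $\alpha(\log x)$ are therefore bounded below, and it remains to absorb a fixed element of $A_0$ into $b$.

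(ii) Translating by $A_\Omega$ and comparing both spaces with $X$, we reduce to the case of the pair $\Omega\subset\Delta$. Call $x$ \emph{deep} if it is $\Delta$-positive and $\alpha(\log x)$ is large for all $\alpha\notin\Omega$.

We first recall the wavefront lemma. If $\bar u\in\overline U_\Omega$ is bounded and $x$ is deep, then $x\bar u=xp$ in $\dot X$, with $p\in P_0$ as close to $1$ as we wish. To see this, write $x=x_0a$ with $x_0$ bounded modulo $\mathbb S$ and $a\in A_0$ dominant. The element $a\bar ua^{-1}$ is close to $1$. Since $x_0P_0$ is open, $x_0a\bar ua^{-1}=x_0p_0$ with $p_0\in P_0$ close to $1$. We take $p=a^{-1}p_0a$.

We claim that, for $x,x'$ deep and $b,b'$ bounded,
\begin{equation}\label{eq key}
xbJ=x'b'J\quad\Longleftrightarrow\quad[x,b]J=[x',b']J .
\end{equation}
Assume one of these equalities. After changing $b$ inside $bJ$, it becomes an equality of points. The big cell $\overline U_\Omega Q_\Omega$ is open and dense. So, multiplying $b$ and $b'$ by the same element of $J$, we may assume that $b=\bar ug$ and $b'=\bar u'g'$ lie in a fixed compact subset of it. Write $x\bar u=xp$ and $x'\bar u'=x'p'$, with $g^{-1}pg$ and $g'^{-1}p'g'$ in $J$. Our assumption now reads $xpg=x'p'g'$ in the first case, and $[x,g]=[x',g']$ in the second. By \eqref{eq cell}, either equality holds in both spaces. The claim follows, since $xbJ=xpgJ=xgJ$ and $[x,b]J=[x,g]J=[x,pg]J$.

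Next we compare volumes. Put $J''=bJb^{-1}$, and let $J'\subset J''$ have an Iwahori factorization. By the wavefront lemma $xJ'=x(J'\cap Q_\Omega)$, and likewise in $X_\Omega$. So the $J'$-orbits of $x$ in $X$ and in $X_\Omega$ have the same volume. In either space,
$$\vol(xJ'')/\vol(xJ')=\vol(J'')/\vol\{j\in J''\mid xj\in xJ'\},$$
and the right side is the same for both by \eqref{eq key}.

It follows that $(E\phi)(xb)=\phi([x,b])$ is well defined and unitary. The assertions about $h$ follow from (i), \eqref{eq height} and \eqref{eq height2}. Enlarging $B$ by the support of a Hecke operator gives the commutation with that operator.
\end{proof}

By (i) and \eqref{eq height}, $\alpha(h)$ is bounded below on $\CO_\Omega$ for $\alpha\in\Omega$, and the number of orbits with $h$ in a unit ball is bounded. Put
$$B_\Theta(t)=\{y\in\CO_\Theta\mid\alpha(h(y))\le t\text{ for }\alpha\in\Theta,\ \alpha(h(y))>t\text{ for }\alpha\notin\Theta\}.$$
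By (ii), $\CO_\Delta$ is identified with the disjoint union of the $B_\Theta(t)$.

Finally, $\gamma_0$ acts on $\dot X$ preserving the measure and $\dot X^\emptyset$, and $\log(x\gamma_0)-\theta^{-1}\log x$ is constant on $\dot X^\emptyset$. It maps $\dot X^{\theta\Omega}$ to $\dot X^\Omega$. So every $J$-biinvariant $f\in C_c^\infty(\tG)$ gives operators $R(f):\CH_\Omega\to\CH_{\theta\Omega}$ with $R(f)T_a=T_{\theta a}R(f)$. By \eqref{eq height}, if $f$ is supported in $\{\sigma\le n\}$, then
\begin{equation}\label{eq propagation}
\langle R(f)\delta_x,\delta_y\rangle\neq0\quad\Longrightarrow\quad|h(y)-\theta h(x)|\ll n .
\end{equation}

\section{Scattering operators}\label{sec scattering}

We argue by induction on $|\Delta|$, assuming the results of this section for $(L_\Omega,X^\Omega)$ with $\Omega\ne\Delta$. Parabolic induction transfers them to $X_\Omega$, and the resulting objects carry a superscript $\Omega$. An operator is called \emph{equivariant} if it commutes with the Hecke algebra of $J$.

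\subsection{The Bernstein center}

Let $\Fz$ be a finite product of components of the Bernstein center of $G$, including all those that act nontrivially on $J$-fixed vectors. It is a finitely generated $*$-algebra. It acts on each $\CH_\Omega$ by commuting normal Hecke operators, and we use the Borel functional calculus on $\Spec\Fz$.

By \cite{BD}, the action of $\Fz$ on $\CH_\Omega$ factors through the Bernstein center of $L_\Omega$. The relevant part of that center is finite over $\Fz$ and contains the $T_a$. Explicitly, consider a cuspidal datum $(M',\rho)$ with $M'\supset A_{\min}$, and let $\omega_\rho$ be the central character of $\rho$. Over this point, the joint spectrum of $\Lambda_\Omega$ consists of characters
\begin{equation}\label{eq roots}
a\mapsto\omega_\rho(ga)^{-1},\qquad g\in W_G,\quad gA_\Omega\subset A_{M'} .
\end{equation}
Each $T_a$ is killed by a monic polynomial $p_a\in\Fz[t]$ whose roots at $(M',\rho)$ are among these numbers and $1$.

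By ordering these roots measurably, we write $\CH_\Omega$ as a finite orthogonal sum of joint spectral subspaces of $\Fz$ and $\Lambda_\Omega$, on each of which every $T_a$ equals a unimodular Borel function of $\Fz$. We call them \emph{sheets}. If $U$ is bounded and equivariant, and $v$ lies in a subspace on which the $T_a$ act in this way, then
\begin{equation}\label{eq sheet}
\|UT_av\|=\|Uv\| .
\end{equation}

For each $\alpha\in\Delta$ we fix $a_\alpha\in\Lambda_{\Delta\setminus\{\alpha\}}\cap\Fa^\Delta$ with $\alpha(a_\alpha)>0$, and write $p_\alpha=p_{a_\alpha}=\sum_kp_{\alpha,k}t^k$. We may assume that all the $p_\alpha$ have the same degree $d$.

\subsection{The discrete spectrum}

Let $D$ be the span of the eigenvectors of $\Fz$ in $L^2(X/\Lambda_\Delta)^J$. The following is the analogue of \cite[Theorem 9.2.1]{SV}.

\begin{lem}\label{lem discrete}
The space $D$ is finite dimensional, and its elements decay exponentially in $|h^\Delta|$ in the basis $(\delta_x)$.
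\end{lem}

\begin{proof}
By Proposition \ref{prop infinity}(i), the $\Fz$-module $C$ of finitely supported vectors is spanned by finitely many families $e_i(n)=\delta_{x_i\prod a_\alpha^{n_\alpha}b_i}$, $n\in\mathbb N^\Delta$. By part (ii) there is $n_0$ such that
$$\sum_kp_{\alpha,k}\,e_i(n+k1_\alpha)=0\qquad\text{whenever }n_\alpha\ge n_0 .$$
So $C$ is generated by the $e_i(n)$ with all $n_\alpha<n_0+d$. Consider the pairs $(\zeta,\phi)$, where $\zeta\in\Spec\Fz$ and $\phi$ is a linear form on $C$ with eigenvalue $\zeta$. They form an algebraic set, with finite dimensional fibers over $\Spec\Fz$.

For such a pair, each array $\phi(e_i(n))$ lies in $\bigotimes_\alpha R_\alpha$, where $R_\alpha$ is the finite dimensional space of sequences satisfying the $\alpha$-th recurrence from $n_0$ on. The sequences in $R_\alpha$ that tend to $0$ decay exponentially. Hence $\phi$ is square-summable if and only if, for every $\alpha$, the finitely many sequences obtained by fixing the other indices below $n_0+d$ tend to $0$. In that case $\phi$ decays exponentially.

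These sequences tend to $0$ if and only if they satisfy, from $n_0$ on, some monic recurrence of order $d$ with all roots in the open unit disc. Such a relation need only be checked at $d$ consecutive indices. By the Tarski--Seidenberg theorem, the set of eigenvalues of $\Fz$ in $L^2(X/\Lambda_\Delta)^J$ is therefore semialgebraic. It is countable by orthogonality, hence finite.
\end{proof}

Thus $D$ is the space of $J$-fixed vectors in the discrete spectrum. Multiplication by $e^{\lambda(h_\Delta)}$ twists the action of $G$ by an unramified character, so it preserves $D$ when $\lambda\in\Lambda_\Delta^\perp$. We define
$$\CD=\int^\oplus_{\CT_\Delta}e^{\lambda(h_\Delta)}D\,d\lambda\subset\CH .$$
Applying this to $X^\Theta$ and inducing, we obtain
$$\CD_\Theta=\int^\oplus_{\CT_\Theta}\Pi_{\Theta,\lambda}^J\,d\lambda\subset\CH_\Theta .$$
The operator $T_a$ acts on the fiber at $\lambda$ by $e^{-\lambda(a)}$. The space $\CD_\Theta$ is stable under bounded functions of $h_\Theta$. For $u\in\Fa_\Theta$, let $1_u$ be the projection of $\CD_\Theta$ onto the level $h_\Theta=u$. These projections have bounded rank, and vanish unless $u$ lies in a fixed lattice.

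\subsection{Bernstein maps}

\begin{prop}\label{prop Bernstein}
For each $\Omega$ there is a unique bounded equivariant map $\beta_\Omega:\CH_\Omega\to\CH$ such that, for $t$ large and $v$ supported where $\alpha(h)>t$ for all $\alpha\notin\Omega$,
\begin{equation}\label{eq Bernstein}
\|\beta_\Omega v-Ev\|\ll e^{-\epsilon t}\|v\| .
\end{equation}
These maps commute with bounded functions of $h_\Delta$ and satisfy $\beta_\Theta=\beta_\Omega\beta^\Omega_\Theta$. The map $\beta_\Omega$ is isometric on any subspace on which $\Lambda_\Omega$ acts by functions of $\Fz$. The orthogonal complement of the images of the $\beta_\Omega$, $\Omega\neq\Delta$, is contained in $\CD$. Finally, the cuspidal data in the spectrum of $\CH$ have finitely many real parts.
\end{prop}

\begin{proof}
Suppose first that $\Omega=\Delta\setminus\{\alpha\}$, and put $T=T_{a_\alpha}$. Let $V\subset\CH_\Omega$ be the space of vectors supported in $\alpha(h)>t_0$, with $t_0$ large. For $v\in V$, the sequence $ET^nv$ has constant norm and satisfies the recurrence given by $p_\alpha$.

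Partition $\Spec\Fz$ into countably many bounded Borel sets $\Xi$ with the following properties. On $\Xi$, the distinct roots $r_j$ of $p_\alpha$ are uniformly separated Borel functions of constant multiplicity. Moreover, each $r_j$ is either unimodular, or stays uniformly on one side of the unit circle. Solving the recurrence gives
$$1_\Xi ET^nv=\sum_jr_j^nP_j(n),$$
where the $P_j$ are polynomials with coefficients in $\CH$. Each summand is a combination of $d$ consecutive terms of the sequence, with bounded coefficients, so it is bounded in $n$. Hence $P_j=0$ if $|r_j|>1$. If $|r_j|=1$, then $P_j$ is the constant
$$\beta_{\Xi,j}v=\lim_{m\to\infty}\frac1m\sum_{m\le n<2m}r_j^{-n}1_\Xi ET^nv .$$
This formula makes sense on the dense subspace $\bigcup_nT^{-n}V$. It defines an equivariant contraction with $\beta_{\Xi,j}T=r_j\beta_{\Xi,j}$. So $\beta_{\Xi,j}$ factors through the spectral projection on $\{\zeta\in\Xi,\ T=r_j(\zeta)\}$. These projections are mutually orthogonal, and so are the images for distinct $\Xi$. Therefore $\beta_\Omega=\sum_{\Xi,j}\beta_{\Xi,j}$ has norm at most $\sqrt d$.

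For $r<1$, let $\Xi_r$ be the set of points where no $p_\alpha$ has a root of modulus in $(r,1)$. The sequence $1_{\Xi_r}(E-\beta_\Omega)T^nv$ is $O(\|v\|)$. It satisfies the recurrence given by the roots of modulus less than $1$, and these have modulus at most $r$. So it is $O(n^dr^n\|v\|)$. This proves \eqref{eq Bernstein} after projection by $1_{\Xi_r}$.

Let $\CH'$ be the orthogonal complement of the images of the $\beta_{\Delta\setminus\{\alpha\}}$, and let $P_r$ be the projection onto $1_{\Xi_r}\CH'$. The estimate just proved gives $\|P_r\delta_x\|\ll e^{-\epsilon\alpha(h(x))}$ for every $\alpha$. Hence $\sum_{x\in\CO_\Delta/\Lambda_\Delta}\|P_r\delta_x\|^2<\infty$. It follows that almost all fibers of $P_r$ over $\CT_\Delta$ have finite rank. Their images are $\Fz$-stable, so the image of $P_r$ lies in $\CD$. Letting $r\to1$, we get $\CH'\subset\CD$.

The spectrum of $\CH$ is thus contained in the union of those of $\CD$ and of the $\CH_{\Delta\setminus\{\alpha\}}$. By Lemma \ref{lem discrete} and induction, it has finitely many real parts. By \eqref{eq roots}, the roots of the $p_\alpha$ take finitely many moduli on it, so it lies in a single $\Xi_r$. This proves \eqref{eq Bernstein} in corank one.

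In general, choose $\alpha\notin\Omega$ and put $\beta_\Omega=\beta_{\Delta\setminus\{\alpha\}}\beta_\Omega^{\Delta\setminus\{\alpha\}}$. It satisfies \eqref{eq Bernstein} because the maps $E$ are transitive. For $a\in\Lambda_\Omega\cap\Fa_\Omega^+$ we have $\|\beta_\Omega T_a^nv\|\to\|v\|$, and the difference $U$ of two maps satisfying \eqref{eq Bernstein} has $UT_a^nv\to0$. By \eqref{eq sheet}, this gives the isometry statement and uniqueness. Transitivity follows from uniqueness. So does commutation with $e^{\lambda(h_\Delta)}$, since conjugation by this function preserves equivariance and fixes $E$.
\end{proof}

By uniqueness, the $\beta_\Omega$ are compatible with shrinking $J$ and with the action of $\gamma_0$. In particular $R(f)\beta_\Omega=\beta_{\theta\Omega}R(f)$ for $f$ on $\tG$. We also have $R(f)\CD_\Theta\subset\CD_{\theta\Theta}$, by transport of structure. Finally, the partition of $\CO_\Delta$ into the sets $B_\Omega(t)$ and \eqref{eq Bernstein} give
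\begin{equation}\label{eq Pythagoras}
\|\Psi\|^2=\sum_\Omega\|\one_{B_\Omega(t)}\beta_\Omega^*\Psi\|^2+O(e^{-\epsilon t})\|\Psi\|^2,\qquad\Psi\in\CH .
\end{equation}

\subsection{The Plancherel decomposition}

\begin{lem}\label{lem decomposition}
Let $U:\CD_\Theta\to\CH_\Omega$ be bounded and equivariant.
\begin{enumerate}
\item[(i)] If $|\Omega|<|\Theta|$, then $U=0$.
\item[(ii)] If $|\Omega|=|\Theta|$, then $U$ maps into $\CD_\Omega$. It is uniquely a sum of bounded equivariant maps $U_w$, $w\in W(\Theta,\Omega)$, with $U_wT_a=T_{wa}U_w$ for $a\in\Lambda_\Theta$.
\item[(iii)] If $|\Omega|>|\Theta|$ and $a\in\Lambda_\Theta$ avoids finitely many proper subspaces, then, for every $t$, the operators $\one[\alpha(h)\le t\text{ for }\alpha\in\Omega]\,UT_a^n$ tend strongly to $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Intersecting with sheets, we write $\CD_\Theta$ as a finite sum of spaces $\int_\Xi^\oplus\mathrm{Ind}(\pi\otimes e^\lambda)^Jd\lambda$. Here $\pi$ is an irreducible representation of $L_\Theta$, and $\Xi$ is a Borel subset of a fundamental domain for $\Lambda_\Theta^\perp$ on which $\lambda$ is a function of the infinitesimal character. Decompose the image of each of these spaces according to the characters \eqref{eq roots}. We find that $U$ is a finite sum of bounded equivariant maps $U'$ with
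\begin{equation}\label{eq component}
T_bU'=U'\,c(b)e^{-\lambda(sb)},\qquad b\in\Lambda_\Omega .
\end{equation}
Here $c$ is a character, and $s:\Fa_\Omega\to\Fa_\Theta$ is an element $g\in W_G$ followed by the orthogonal projection. Assume $U'\neq0$. Then $c$ is unitary. The rational map $s$ is injective, because $T_b$ has no eigenvector for $b\neq0$. This proves (i).

In case (ii), part (i) gives $(\beta^\Omega_{\Omega'})^*U'=0$ for $\Omega'\subsetneq\Omega$, so $U'$ maps into $\CD_\Omega$. Applying the same decomposition to $U'^*$, we see that $s^{-1}$ is also an element of $W_G$ followed by a projection. Both $s$ and $s^{-1}$ are then contractions, so $s$ is an isometry and $g\Fa_\Omega=\Fa_\Theta$. By \eqref{eq roots}, the relation \eqref{eq component} now says $T_bU'=U'T_{gb}$.

Take a generic $u\in\Fa_\Omega^+$, and $w\in W$ such that $wgu$ is dominant. Two dominant vectors that are $W_G$-conjugate are equal, so $wgu=u$. As $u$ is generic, $wg=1$ on $\Fa_\Omega$. This gives the decomposition in (ii). It is unique because, for generic $a$, $U_w$ is the weak limit of $T_{wa}^{-n}UT_a^n$.

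In case (iii), take $a\notin s(\Fa_\Omega)$, and let $\Phi\in\CD_\Theta$ be bounded as a function of $\lambda$. The subset of $\CO_\Omega$ in question consists of the $\Lambda_\Omega$-orbits of finitely many points $y$. So the squared norm of the restriction of $U'T_a^n\Phi$ to it is
$$\sum_y\sum_{b\in\Lambda_\Omega}\Big|\int e^{-\lambda(sb+na)}\langle\Phi(\lambda),(U'^*\delta_y)(\lambda)\rangle\,d\lambda\Big|^2 .$$
The points $sb+na$ are distinct and lie in a fixed lattice. By Bessel's inequality this expression is summable over $n$, so it tends to $0$. Such $\Phi$ are dense, which proves (iii).
\end{proof}

Let $j_\Theta$ be the restriction of $\beta_\Theta$ to $\CD_\Theta$. By the lemma, we can define $S_w:\CD_\Theta\to\CD_\Omega$ by
\begin{equation}\label{eq jj}
j_\Omega^*j_\Theta=\sum_{w\in W(\Theta,\Omega)}S_w,\qquad S_wT_a=T_{wa}S_w .
\end{equation}

\begin{thm}\label{thm Plancherel}
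The operators $S_w$ are unitary, and
$$j_\Omega S_w=j_\Theta,\qquad S_{w'}S_w=S_{w'w},\qquad\sum_{[\Theta]}|W(\Theta)|^{-1}j_\Theta j_\Theta^*=1 .$$
If $\Theta,\Omega\subset\Omega'$ and $w$ fixes $\Fa_{\Omega'}$ pointwise, then $S_w=S_w^{\Omega'}$, and $S_w$ commutes with bounded functions of $h_{\Omega'}$.
\end{thm}

\begin{proof}
Let $\Phi\in\CD_\Theta$ lie in a sheet, and choose a generic $a\in\Lambda_\Theta$ with $wa\in\Fa_\Omega^+$. Apply \eqref{eq Pythagoras} to $\Psi=j_\Theta T_a^n\Phi$, which has norm $\|\Phi\|$, and let $n\to\infty$. By Lemma \ref{lem decomposition}, only the subsets $\Omega'$ with $|\Omega'|=|\Theta|$ contribute. For these, $\beta_{\Omega'}^*\Psi=\sum_{w'}T_{w'a}^nS_{w'}\Phi$. A summand escapes from $B_{\Omega'}(t)$ unless $w'a$ is dominant, that is, unless $w'=w$. Letting $t\to\infty$, we obtain $\|S_w\Phi\|=\|\Phi\|$. The operator $S_w^*S_w$ preserves sheets, and $S_w^*=S_{w^{-1}}$ by \eqref{eq jj}. Hence $S_w$ is unitary.

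By Proposition \ref{prop Bernstein}, $j_\Theta\Phi$ and $j_\Omega S_w\Phi$ both have norm $\|\Phi\|$. Their inner product is $\sum_{w'}\langle S_{w'}\Phi,S_w\Phi\rangle$. Since $T_a$ acts on $\Phi$ by a function of $\Fz$, each term equals $\langle T_{w'a}^nS_{w'}\Phi,T_{wa}^nS_w\Phi\rangle$, which tends to $0$ if $w'\neq w$. So the inner product is $\|\Phi\|^2$, and $j_\Omega S_w=j_\Theta$.

An equivariant operator on $\CD_\Theta$ that commutes with $\Lambda_\Theta$ preserves sheets. It is therefore zero if $j_\Theta$ kills its image. Consequently $S_w$ is the only bounded equivariant map with $S_wT_a=T_{wa}S_w$ and $j_\Omega S_w=j_\Theta$. This gives the composition law, commutation with $e^{\lambda(h_\Delta)}$, and, by transitivity of the Bernstein maps, $S_w=S_w^{\Omega'}$.

Finally, \eqref{eq jj} shows that $\sum_{[\Theta]}|W(\Theta)|^{-1}j_\Theta j_\Theta^*$ is the identity on the image of each $j_\Omega$. These images span a dense subspace, by Proposition \ref{prop Bernstein} and induction.
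\end{proof}

\subsection{Exponential decay}

\begin{prop}\label{prop decay}
We have $\|1_{u'}S_w1_u\|\ll e^{-\epsilon|u'-wu|}$. In particular, the fibers $S_w(\lambda)$ are real analytic in $\lambda$.
\end{prop}

\begin{proof}
The chambers of $\Fa_\Theta$ are the sets $w^{-1}\Fa_\Omega^+$, $w\in W(\Theta,\Omega)$. Following a gallery, we write $w$ as a product of elements, each of which fixes a wall pointwise. The estimate is stable under composition. By Theorem \ref{thm Plancherel} and induction, we may thus assume that $\Theta=\Delta\setminus\{\alpha\}$, and that $w\in W(\Theta,\Theta')$ corresponds to the second chamber of $\Fa_\Theta$.

Let $\CE$ be $\CD_\Theta\oplus\CD_{\Theta'}$ if $\Theta'\ne\Theta$, and $\CD_\Theta$ otherwise, cut down to one level of $h_\Delta$. There are finitely many levels modulo $\Lambda_\Delta$. The Bernstein maps give $j:\CE\to\CH$ with $j^*j=1+S$, where $S$ is the unitary involution defined by $S_w^{\pm1}$. Let $T$ be $T_{a_\alpha}$ on $\CD_\Theta$ and $T_{-wa_\alpha}$ on $\CD_{\Theta'}$, so that $ST=T^{-1}S$.

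Write $\CE=\bigoplus_{n\in\mathbb Z}T^n\CE_0$, where $\CE_0$ is a finite sum of levels. Identify $\CE$ with $\CE_0$-valued functions on the unit circle, $T$ being multiplication by $z$. Then $(S\Phi)(z)=s(z)\Phi(z^{-1})$, where $s(z)=\sum s_nz^n$ is unitary almost everywhere. We must show that $s_n$ decays exponentially in both directions.

\emph{Decay as $n\to+\infty$.} Let $\Phi,\Phi'\in\CE_0$. By Lemma \ref{lem discrete}, up to $O(e^{-\epsilon n})$, the components of $T^n\Phi$ are supported within distance $\delta n$ of $na_\alpha$ and of $-nwa_\alpha$ respectively. These two balls are disjoint if $\Theta'\neq\Theta$. So \eqref{eq Bernstein} gives
$$\langle jT^n\Phi,jT^m\Phi'\rangle=\langle T^n\Phi,T^m\Phi'\rangle+O(e^{-\epsilon n}),\qquad m=n,\,n+1 .$$
This says that $s_{n+m}=O(e^{-\epsilon n})$. Hence $s$ is the boundary value of a bounded holomorphic function on an annulus $1<|z|<1+\delta$.

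\emph{A finiteness property.} Let $\CE_+$ and $\CE_-$ be the parts of $\CE$ with $n>0$ and $n\le0$, and let $P_\pm$ be the projections onto them. Let $\CE^S$ be the space fixed by $S$. Apply \eqref{eq Pythagoras}, with $t$ large, to $j\Phi$ for $\Phi\in\CE^S$. By Lemma \ref{lem decomposition}, only $\Omega=\Delta,\Theta,\Theta'$ contribute. We get
$$\|\Phi\|\ll\|P_+\Phi\|+\|C\Phi\|,$$
with $C$ of finite rank. Taking adjoints, we see that $(1+S)\CE_+$ has finite codimension in $\CE^S$.

The subspace $\CE'=\CE_++S\CE_+$ is closed, since $P_+SP_+$ is compact by the first step. Up to finite dimensional spaces, it contains $\CE^S$ and is stable under $T$. So, up to a finite dimensional space, it contains $\CE^S+T\CE^S$. The latter contains the dense subspace $(T^2-1)\CE$, because $T^2-1=T(1+S)T-(1+S)$. Therefore $\CE'$ has finite codimension. Equivalently, the image of the Toeplitz operator $P_-s:\CE_-\to\CE_-$ has finite codimension.

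\emph{Decay as $n\to-\infty$.} We use a standard argument on Toeplitz operators (see \cite{Dou}). Suppose that $s(z_m)^*e_m\to0$, with $|z_m|\downarrow1$ and unit vectors $e_m\in\CE_0$. Let $k_m$ be the normalized reproducing kernel at $z_m$ of the Hardy space of $|z|>1$. The unit vectors $k_me_m\in\CE_-$ tend weakly to $0$, and
$$P_-s^*(k_me_m)=k_m\,s(z_m)^*e_m+o(1)\longrightarrow0 .$$
Indeed, the first equality is exact for $\sum_{n\le0}s_nz^n$, and the rest of $s$ is continuous near the circle. This is impossible, since $P_-s^*$ has closed image and finite dimensional kernel on $\CE_-$.

So $s^{-1}$ is bounded on an outer annulus. The function $(s(1/\bar z)^*)^{-1}$ is then bounded and holomorphic on an inner annulus, and it has boundary value $s$ by unitarity. This gives the required decay.
\end{proof}

\section{Truncations}\label{sec truncation}

\subsection{The truncation operator}

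For $Y\in\Fa^\Delta$, put
$$\phi^Y(u)=\prod_{\alpha\in\Delta}\one[\varpi_\alpha(u-Y)\le0],\qquad\tau_\Omega^Y(u)=\prod_{\alpha\notin\Omega}\one[\varpi_\alpha(u-Y)>0],$$
$$\widehat\kappa_Y=\sum_\Omega(-1)^{|\Delta\setminus\Omega|}\beta_\Omega\,\tau_\Omega^Y(h)\,\beta_\Omega^* .$$
The operator $\widehat\kappa_Y$ is self-adjoint and commutes with functions of $h_\Delta$.

\begin{thm}\label{thm truncation}
Fix $\epsilon_0>0$. For $Y$ large with $d(Y)>\epsilon_0|Y|$, the restriction of $\widehat\kappa_Y-\phi^Y(h)$ to any level of $h_\Delta$ has trace norm $O(e^{-\epsilon|Y|})$.
\end{thm}

\begin{proof}
Write $p(v)$ for the operator $\langle\cdot,v\rangle v$. Then
$$\beta_\Omega\tau_\Omega^Y(h)\beta_\Omega^*=\sum_{x\in\CO_\Omega}\tau^Y_\Omega(h(x))\,p(\beta_\Omega\delta_x),$$
a strongly convergent sum of positive operators. Fix $t$ as in Proposition \ref{prop infinity}. Each $x\in\CO_\Omega$ corresponds to a unique pair $(\Theta,y)$, where $\Theta\subset\Omega$ and $y\in\CO_\Theta$ satisfies $\alpha(h(y))\le t$ for $\alpha\in\Theta$ and $\alpha(h(y))>t$ for $\alpha\in\Omega\setminus\Theta$. We write $x=y_\Omega$, and group the terms of $\widehat\kappa_Y$ according to $(\Theta,y)$.

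Fix $(\Theta,y)$, and put
$$u=h(y),\qquad\Delta_1=\{\alpha\mid\alpha(u)>t\},\qquad\Delta_2=\{\alpha\mid\varpi_\alpha(u-Y)>0\}.$$
The contribution of $(\Theta,y)$ is
\begin{equation}\label{eq contribution}
\sum_{\Theta\cup(\Delta\setminus\Delta_2)\,\subset\,\Omega\,\subset\,\Theta\cup\Delta_1}(-1)^{|\Delta\setminus\Omega|}\,p(\beta_\Omega\delta_{y_\Omega}).
\end{equation}
If $\Delta_2=\emptyset$, only $\Omega=\Delta$ can occur. These contributions add up to exactly $\phi^Y(h)$.

Suppose that $\Delta_2\neq\emptyset$ and that the sum \eqref{eq contribution} is not empty. Choose $\alpha\in\Delta_2$ maximizing $m=\alpha(u)$. The first inequality of \eqref{eq obtuse}, applied to $u-Y$, shows that some root in $\Delta_2$ is positive on $u-Y$. Hence $m>d(Y)>t$. It also gives $|(u-Y)_+|\ll m$. The roots outside $\Delta_2$ lie in $\Theta\cup\Delta_1$, so they are bounded below on $u$. The second inequality therefore gives $|(u-Y)_-|\ll|Y|$. Altogether $|u^\Delta|\ll m$.

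Since $\alpha\in\Delta_1\cap\Delta_2$, the terms of \eqref{eq contribution} come in pairs $\Omega$, $\Omega'=\Omega\sqcup\{\alpha\}$, with opposite signs. By transitivity and \eqref{eq Bernstein},
$$\|\beta_\Omega\delta_{y_\Omega}-\beta_{\Omega'}\delta_{y_{\Omega'}}\|\ll\|(\beta_\Omega^{\Omega'}-E)\delta_{y_\Omega}\|\ll e^{-\epsilon m}.$$
So \eqref{eq contribution} has trace norm $O(e^{-\epsilon m})$, where $m\gg|Y|+|u^\Delta|$. On a level of $h_\Delta$, the number of $y$ with $|u^\Delta|\le n$ grows polynomially in $n$. Summing over $y$ proves the theorem.
\end{proof}

\subsection{The twisted truncation function}

Fix $f$ as in Theorem \ref{thm spectral}, and take $J$ such that $f$ is $J$-biinvariant. Unless stated otherwise, $Y\in\Fa^\theta$ is large and satisfies $d(Y)>\epsilon_0|Y|$. A quantity is \emph{negligible} if it is $O(|Y|^{-k})$ for all $k$. Since $A_{\tG}=1$, we have $\Fa^\theta\subset\Fa^\Delta$.

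In the tempered case, write $f=\sum_nf_n$, with $f_n$ supported where $n\le\sigma<n+1$. The Schwartz space embeds continuously in the reduced $C^*$-algebra, so $\|R(f_n)\|$ decreases rapidly on $\CH$. The same holds on $\CH_\Omega$, whose sheets embed isometrically in $\CH$. In all cases, \eqref{eq propagation} therefore gives, for every $k$,
\begin{equation}\label{eq offdiagonal}
|\langle R(f)\delta_x,\delta_x\rangle|\ll(1+|h(x)-\theta h(x)|)^{-k},\qquad\|1_{u'}R(f)1_u\|\ll(1+|u'-\theta u|)^{-k}.
\end{equation}
On the orbits of $\CO_\Delta$ in the support of $\kappa_Y$ we have $|h|\ll|Y|+|h-\theta h|$. Thus
$$I_Y(f)=\sum_{x\in\CO_\Delta}\kappa_Y(x)\langle R(f)\delta_x,\delta_x\rangle$$
converges absolutely, and the part where $|h-\theta h|>\delta|Y|$ is negligible.

\begin{lem}\label{lem compare}
Replacing $\kappa_Y$ by the function defined in \cite[\S6.2]{BW} changes $I_Y(f)$ by a negligible amount.
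\end{lem}

\begin{proof}
We identify the affine space of parameters in \cite{BW} with $\Fa^\theta$ by means of $P_0$. Their cutoff is then given by the same inequalities as ours, with $h$ replaced by $h'(Hmk)=H_{X_M}(m)$. By \cite[Lemma 3.9 and Proposition 3.11]{BW}, for $x$ $\Delta$-positive and $b$ bounded, we have $h'(xb)=\log x+O(1)$. Moreover, if $\alpha(\log x)$ is large, then $\varpi_\alpha(h'(xb))=\varpi_\alpha(h[x,b]_{\Delta\setminus\{\alpha\}})$. So $h'-h$ is bounded on $\CO_\Delta$, and $\varpi_\alpha(h')=\varpi_\alpha(h)$ whenever $\alpha(h)$ is large.

Suppose that the two cutoffs differ at an orbit with $|h-\theta h|\le\delta|Y|$. Then all the $\varpi_{O'}(h-Y)$ are bounded above, and for some $O$ we have $\varpi_O(h-Y)=O(1)$ and $\varpi_O(h')\neq\varpi_O(h)$. As simple roots are obtuse, the first two facts give $\alpha(h)\ge d(Y)-O(\delta|Y|)$ for all $\alpha\in O$. For $\delta$ small, this contradicts the third.
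\end{proof}

The next lemma expresses the twisted cutoff through untwisted ones. Write $\kappa_Y=\widetilde\phi^Y(h)$. Let $\mathcal A\subset\Fa$ be defined by the conditions $\varpi_\alpha(u)\in m_0^{-1}\mathbb Z$, $\alpha\in\Delta$, where the integer $m_0$ is chosen so that $\mathcal A$ contains all values of $h$ and of its projections $h_\Omega$. Fix $\delta$ small in terms of $\epsilon_0$, and put $\psi(u)=\one[|u_\Delta|\le\delta|Y|]$.

\begin{lem}\label{lem staircase}
There are bounded integers $n_{Y'}$, indexed by the $Y'\in\mathcal A\cap\Fa^\Delta$ with $|Y'-Y|\ll\delta|Y|$, and a constant $\delta'>0$, such that
\begin{equation}\label{eq staircase}
\psi(u)\sum_{Y'}n_{Y'}\phi^{Y'}(u)=\widetilde\phi^Y(u)\qquad\text{for }u\in\mathcal A,\ |u-\theta u|\le\delta'|Y| .
\end{equation}
Moreover, $I_Y(f)-\sum_{Y'}n_{Y'}\Tr(\psi(h)\widehat\kappa_{Y'}R(f))$ is negligible.
\end{lem}

\begin{proof}
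Put $g(u)=\widetilde\phi^Y(u)\prod_\alpha\one[\varpi_\alpha(u-Y)\le\delta|Y|]$. Then $\psi g=\widetilde\phi^Y$ when $|u-\theta u|\le\delta'|Y|$, for $\delta'$ small. Let $n_{Y'}$ be the value at $Y'$ of $\prod_\alpha(1-t_\alpha)g$, where $t_\alpha$ increases the coordinate $\varpi_\alpha$ by $1/m_0$. Since $g$ vanishes when one coordinate is large, telescoping gives $g=\sum n_{Y'}\phi^{Y'}$ on $\mathcal A$.

If $n_{Y'}\neq0$, then $\varpi_\alpha(Y'-Y)\le\delta|Y|$ for all $\alpha$. If one of these coordinates were less than $-|\Delta|(\delta|Y|+1)$, then $g$ would be independent of it on the cube at $Y'$, and $n_{Y'}$ would vanish. Hence $|Y'-Y|\ll\delta|Y|$.

By \eqref{eq offdiagonal}, $I_Y(f)$ differs negligibly from $\Tr((\psi g)(h)R(f))$. The numbers of points $Y'$ and of levels of $h_\Delta$ involved are polynomial in $|Y|$, and $d(Y')\gg|Y|$. So Theorem \ref{thm truncation} gives the last assertion.
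\end{proof}

\section{The spectral expansion}\label{sec spectral}

\subsection{The operators $\Gamma^Y_{\tw}$}

Fix $\Theta$ and $\tw\in\widetilde W(\Theta)$, and put $\Fb=\Fa_\Theta^{\tw}\cap\Fa^\Delta$. Everything in this subsection also applies with $\theta$ and $\tw$ both replaced by the identity. In that case $\Fb=\Fa_\Theta\cap\Fa^\Delta$, and we write $\Gamma^Y_\Theta$ for the resulting operator.

Let $c$ be a chamber of $\Fb$, and let $u\in c$. The dominant vector $w_cu$ is fixed by an element $w'\theta$ of $W\theta$, conjugate to a lift of $\tw$. Since $\theta w_cu$ is also dominant, $w_cu$ is fixed by both $\theta$ and $w'$. It follows that
$$w_cc=(\Fa_\Omega^+\cap\Fa^\Delta)^\theta$$
for a $\theta$-stable subset $\Omega=\Omega_c$. So $c$ is a simplicial cone, whose edges are spanned by the $w_c^{-1}\varpi_O$ with $O\not\subset\Omega$. Its inward normals form an obtuse basis $\Delta_c$ of $\Fb$, and $\langle\alpha,Y_c\rangle\gg d(Y)$ for $\alpha\in\Delta_c$ when $d(Y)>0$.

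For $w\in W(\Theta,\Theta')$ and a bounded function $g$ on $\Fa_\Theta$, define an operator on $\CD_\Theta$ by
$$\Op_w(g)=S_w^{-1}\,g(w^{-1}h_{\Theta'})\,S_w .$$
By Proposition \ref{prop decay}, if $|g|\le1$ then
\begin{equation}\label{eq pseudolocal}
\|1_u\Op_w(g)\|\ll e^{-\epsilon\dist(u,\,\mathrm{supp}\,g)},\qquad\|1_u\Op_w(g)1_{u'}\|\ll e^{-\epsilon|u-u'|}.
\end{equation}

Let $p$ be a facet of $\Fb$, and suppose that $g$ factors through the projection onto the span of $p$. Then $\Op_w(g)$ is the same for all $w$ such that $wp$ is dominant. Indeed, $wp$ lies in some $\Fa_{\Omega'}^+$, two choices of $w$ differ by an element fixing $\Fa_{\Omega'}$ pointwise, and Theorem \ref{thm Plancherel} applies. We denote this operator by $\Op_p(g)$.

Let $\tau_p^Y$ be the characteristic function of the $u\in\Fa_\Theta$ with $\langle u-Y_c,e\rangle>0$ for all edges $e$ of $p$. Here $c$ is any chamber having $p$ as a face, and the choice does not matter. We define
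$$\Gamma^Y_{\tw}=\sum_p(-1)^{\dim p}\Op_p(\tau_p^Y).$$

Fix a chamber $c_0$. For a chamber $c$, let $\Delta_c^-$ be the set of $\alpha\in\Delta_c$ that are negative on $c_0$. Write $u_\Fb-Y_c=\sum_{\alpha\in\Delta_c}z_\alpha\alpha$, where $u_\Fb$ is the projection of $u$ to $\Fb$. Let $\phi^Y_{c,c_0}(u)$ be $(-1)^{|\Delta_c^-|}$ if $\{\alpha\mid z_\alpha>0\}=\Delta_c^-$, and $0$ otherwise.

\begin{lem}\label{lem cones}
We have $\Gamma^Y_{\tw}=\sum_c\Op_c(\phi^Y_{c,c_0})$. Moreover:
\begin{enumerate}
\item[(i)] for all $Y$ and $u$, $\|1_u\Gamma^Y_{\tw}\|\ll e^{-\epsilon(|u_\Fb|-|Y|)}$;
\item[(ii)] if $\dist(u_\Fb,c_0)\le\delta d(Y)$, then $\|1_u(\Gamma^Y_{\tw}-\Op_{c_0}(\phi^Y_{c_0,c_0}))\|\ll e^{-\epsilon d(Y)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The identity is Arthur's decomposition into cones (compare \cite[\S1.8]{LW}). It holds for operators because it only groups together faces of a common chamber. Move a point of $p$ slightly in the direction of $c_0$. We enter the chamber $c$ exactly when $p$ is a face of $c$ containing the edges dual to $\Delta_c^-$. The sum of $(-1)^{\dim p}\tau^Y_p$ over these faces is $\phi^Y_{c,c_0}$.

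Let $v$ be in the support of $\phi^Y_{c,c_0}$. Then $\langle v-Y_c,\nu\rangle\le0$ for all $\nu\in\overline{c_0}$. Choosing $c_0$ with $u_\Fb\in\overline{c_0}$, we get $|u-v|\ge|u_\Fb|-|Y|$. So (i) follows from \eqref{eq pseudolocal}.

If $c\neq c_0$, then \eqref{eq obtuse}, applied to the basis $\Delta_c$, gives $\alpha\in\Delta_c^-$ with $\langle\alpha,v\rangle>\langle\alpha,Y_c\rangle\gg d(Y)$. As $\alpha$ is negative on $c_0$, we get $\dist(v_\Fb,c_0)\gg d(Y)$. This proves (ii).
\end{proof}

For an operator $C$ on $\CD_\Theta$, put $\tr C=\sum_u\Tr(1_uC1_u)$. By Proposition \ref{prop decay}, \eqref{eq offdiagonal} and \eqref{eq pseudolocal}, we have
\begin{equation}\label{eq transversal}
|\Tr(1_u\Gamma S_wR(f)1_u)|\ll(1+\dist(u,\Fa_\Theta^{\tw}))^{-k}
\end{equation}
for $\Gamma=\Gamma^Y_{\tw}$ or $\Gamma=\Gamma_\Theta^{Y'}$, uniformly in $Y$ and $Y'$. Together with Lemma \ref{lem cones}(i), this shows that, for every $Y\in\Fa^\theta$, the following expression converges absolutely:
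\begin{equation}\label{eq Jspec}
J_Y^{\spec}(f)=\sum_{[\Theta]}|W(\Theta)|^{-1}\sum_{\tw=w\theta\in\widetilde W(\Theta)}\tr\big(\Gamma_{\tw}^YS_wR(f)\mid\CD_\Theta\big).
\end{equation}

\subsection{An exact Maass--Selberg relation}

\begin{prop}\label{prop MS}
For every $Y\in\Fa^\Delta$, we have $\widehat\kappa_Yj_\Theta=j_\Theta\Gamma_\Theta^Y$.
\end{prop}

\begin{proof}
For each facet $p$ of $\Fa_\Theta\cap\Fa^\Delta$, choose $w_p\in W(\Theta,\Theta_p)$ making $p$ dominant. Then $w_pp=\Fa_\Omega^+\cap\Fa^\Delta$ for some $\Omega\supset\Theta_p$, which we call the type of $p$. We claim that
$$\beta_\Omega^*j_\Theta=\sum_{p\text{ of type }\Omega}j^\Omega_{\Theta_p}S_{w_p}.$$
By Theorem \ref{thm Plancherel} for $X_\Omega$, it suffices to check this after applying $(j_{\Theta'}^\Omega)^*$ for all $\Theta'\subset\Omega$. The left side becomes $\sum_{w\in W(\Theta,\Theta')}S_w$. The right side becomes the sum of the $S_{w'w_p}$, where $w'\in W(\Theta_p,\Theta')$ fixes $\Fa_\Omega$ pointwise. Each $w$ is uniquely of this form, with $p=w^{-1}(\Fa_\Omega^+\cap\Fa^\Delta)$. This proves the claim.

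The function $\tau_\Omega^Y(h)$ depends only on $h_\Omega$, so it commutes with $j^\Omega_{\Theta_p}$. Moreover $\beta_\Omega j^\Omega_{\Theta_p}=j_\Theta S_{w_p}^{-1}$. Hence
$$\beta_\Omega\tau_\Omega^Y(h)\beta_\Omega^*j_\Theta=j_\Theta\sum_{p\text{ of type }\Omega}\Op_p(\tau_p^Y).$$
We conclude by summing over $\Omega$, since $\dim p=|\Delta\setminus\Omega|$.
\end{proof}

\subsection{Comparison of the weights}

We now prove the estimate in Theorem \ref{thm spectral}. Use Theorem \ref{thm Plancherel}, the adjoint of Proposition \ref{prop MS}, the relation $R(f)j_\Theta=j_{\theta\Theta}R(f)$, and \eqref{eq jj}. They give
$$\Tr(\psi(h)\widehat\kappa_{Y'}R(f))=\sum_{[\Theta]}|W(\Theta)|^{-1}\sum_{\tw\in\widetilde W(\Theta)}\tr\big(\psi(h)\Gamma_\Theta^{Y'}S_wR(f)\big).$$
Fix $\Theta$ and $\tw$, and put $\Gamma'=\psi(h)\sum n_{Y'}\Gamma_\Theta^{Y'}$. By Lemma \ref{lem staircase}, it suffices to show that
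$$\sum_u\Tr\big(1_u(\Gamma'-\Gamma^Y_{\tw})S_wR(f)1_u\big)$$
is negligible. Recall that $\sum|n_{Y'}|$ is polynomial in $|Y|$. By \eqref{eq transversal} and Lemma \ref{lem cones}(i), we may restrict the sum to the $u$ with $|u|\ll|Y|$ and $\dist(u,\Fb)\le\delta''|Y|$, where $\delta''>0$ is as small as we like. There are polynomially many such $u$.

Given such a $u$, choose a chamber $c$ of $\Fb$ with $u_\Fb\in\overline c$, and let $w_c\in W(\Theta,\Theta')$. Then $u$ is within $\delta''|Y|$ of the chamber $w_c^{-1}\Fa_{\Theta'}^+$ of $\Fa_\Theta$. Apply Lemma \ref{lem cones}(ii) to $\Gamma_\Theta^{Y'}$ and this chamber. By \eqref{eq redundant}, the cone function that appears is $v\mapsto\phi^{Y'}(w_cv)$. So, up to an exponentially small error,
$$1_u\Gamma'=1_u\Op_{w_c}(g),\qquad g(v)=\psi(v)\sum n_{Y'}\phi^{Y'}(w_cv).$$

Only the $v$ with $w_cv\in\mathcal A$ occur here. If $|v-u|\le\delta''|Y|$, then $w_cv$ is within $2\delta''|Y|$ of $\Fa_{\Omega_c}^\theta$. So $g(v)=\widetilde\phi^Y(w_cv)$ by \eqref{eq staircase}, and this equals $\phi^Y_{c,c}(v)$ by the twisted form of \eqref{eq redundant}. By \eqref{eq pseudolocal}, $1_u\Gamma'$ is therefore exponentially close to $1_u\Op_c(\phi^Y_{c,c})$. So is $1_u\Gamma_{\tw}^Y$, by Lemma \ref{lem cones}(ii). Hence $I_Y(f)-J_Y^{\spec}(f)$ is negligible.

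\subsection{End of the proof of Theorem \ref{thm spectral}}

Put $A=S_wR(f)$ and $F(Y)=\tr(\Gamma_{\tw}^YA)$, for arbitrary $Y\in\Fa^\theta$. We must show that $F$ is a quasi-polynomial and find its polynomial part.

For $\nu\in\Fb^*_{\mathbb C}$ with small real part, put
$$M_c(\nu)=e^{\nu(h_\Theta)}\Op_c(e^{-\nu}),\qquad M^Y(\nu)=\sum_ce^{\nu(Y_c)}\epsilon_c(\nu)M_c(\nu).$$
By Proposition \ref{prop decay}, $M_c(\nu)$ is holomorphic in $\nu$, and its blocks $1_uM_c(\nu)1_{u'}$ decay exponentially in $|u-u'|$, uniformly in $\nu$. It commutes with $\Lambda_\Theta$, and acts on the fiber at $\lambda$ by $S_{w_c}(\lambda-\nu)^{-1}S_{w_c}(\lambda)$.

Suppose that $c$ and $c'$ are adjacent, and that $\nu$ lies in the complexified span of their common wall $p$. Then $\nu(Y_c)=\nu(Y_{c'})$, and $M_c(\nu)=M_{c'}(\nu)$ because both are defined by $\Op_p$. The functions $\epsilon_c$ and $\epsilon_{c'}$ have opposite residues there. As for any $(G,M)$-family \cite[\S6]{A81}, the sum $M^Y(\nu)$ is therefore holomorphic, jointly in $\nu$ and $\lambda$ on the fibers. In particular, the limit $\CM^Y_{\tw}(\lambda)$ exists and is the fiber of $M^Y(0)$. For fixed $\nu$, $M^Y(\nu)$ is a sum of the exponentials $e^{\nu(Y_c)}$ multiplied by polynomials in $Y$ of degree at most $\dim\Fb$.

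When $\mathrm{Re}\,\nu\in c_0$, we have $\int_\Fb\phi^Y_{c,c_0}(v)e^{\nu(v)}dv=e^{\nu(Y_c)}\epsilon_c(\nu)$. Let $\varphi\in C_c^\infty(\Fa^\theta)$, and put $M^\varphi(\nu)=\int\varphi(Y)M^Y(\nu)dY$. Since each map $Y\mapsto Y_c$ is onto $\Fb$, $M^\varphi$ is a Schwartz function of $\mathrm{Im}\,\nu$. Apply Fourier inversion to each term of Lemma \ref{lem cones}, sum over $c$, and move the contour to the imaginary axis. We get, block by block,
$$\int\varphi(Y)\Gamma_{\tw}^Y\,dY=\int_{i\Fb^*}e^{-\nu(h_\Theta)}M^\varphi(\nu)\,d\nu .$$

The operator $M^\varphi(\nu)A$ commutes with the lattice $\Lambda_\Fb=\Lambda_\Theta\cap\Fb$, and its diagonal blocks decrease rapidly away from $\Fb$. For such an operator $C$, define its trace per unit volume by
$$\overline{\tr}\,C=\vol(\Fb/\Lambda_\Fb)^{-1}\sum_{u\bmod\Lambda_\Fb}\Tr(1_uC1_u).$$
Poisson summation over $\Lambda_\Fb$ gives the following identity of distributions in $Y$:
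\begin{equation}\label{eq Poisson}
F(Y)=\sum_{\nu\in\Lambda_\Fb^\perp}\overline{\tr}\big(e^{-\nu(h_\Theta)}M^Y(\nu)A\big).
\end{equation}

Choose a rational lattice in $\Fa^\theta$ that every map $Y\mapsto Y_c$ sends into $\Lambda_\Fb$. Each term of \eqref{eq Poisson} is killed by any product of $\dim\Fb+1$ difference operators along this lattice. So the same holds for $F$ almost everywhere. It then holds everywhere, since $F$ is constant on the half-open boxes of a grid in the coordinates $\varpi_O(Y)$. Thus $F$ is a quasi-polynomial.

For $\nu\ne0$, all the characters $Y\mapsto e^{\nu(Y_c)}$ are nontrivial. Convolve \eqref{eq Poisson} with a test function whose Fourier transform is $1$ to high order at the trivial character, and vanishes to high order at the other periodic characters. We see that the polynomial part of $F$ is $\overline{\tr}(M^Y(0)A)$.

It remains to compute $\overline{\tr}\,C$ for $C=M^Y(0)A$, which satisfies $CT_a=T_{\tw a}C$. Let $(e_i)$ be an orthonormal basis of the levels in a fundamental domain for $\Lambda_\Theta$. For $\lambda\in\CT_\Theta^{\tw}$,
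$$\Tr(C\mid\Pi_{\Theta,\lambda})=\sum_i\sum_{a\in\Lambda_\Theta}e^{\lambda(a)}\langle CT_ae_i,e_i\rangle .$$
Averaging over $\CT_\Theta^{\tw}$ retains the terms $a=b-\tw^{-1}b$ with $b\in\Lambda_\Theta/\Lambda_\Fb$. For these, $\langle CT_ae_i,e_i\rangle=\langle CT_be_i,T_be_i\rangle$. So the average equals $\vol(\Fb/\Lambda_\Fb)\,\overline{\tr}\,C$.

Let $\Lambda'$ and $\Lambda''$ be the projections of $\Lambda_\Theta$ to $\Fb$ and to its orthogonal complement $\Fb^\perp$ in $\Fa_\Theta$. The group $\CT_\Theta^{\tw}$ has $[\Lambda_\Theta\cap\Fb^\perp:(1-\tw)\Lambda'']$ components, each of volume $\vol(\Fb/\Lambda')^{-1}$. Since $[\Lambda':\Lambda_\Fb]=[\Lambda'':\Lambda_\Theta\cap\Fb^\perp]$, its total volume is $|\det(1-\tw\mid\Fb^\perp)|/\vol(\Fb/\Lambda_\Fb)$. Therefore
$$\overline{\tr}\,C=|\det(1-\tw\mid\Fa_\Theta/\Fb)|^{-1}\int_{\CT_\Theta^{\tw}}\Tr(C\mid\Pi_{\Theta,\lambda})\,d\lambda .$$
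This gives \eqref{eq main} and completes the proof of Theorem \ref{thm spectral}.\qed

\begin{rmk}\label{rmk center}
If $A_{\tG}\neq1$, the integral defining $I_Y(f)$ is taken modulo $A_{\tG}$, as in \cite{BW}. For a suitable Haar measure it is the sum over $\CO_\Delta/\Lambda_\Delta^\theta$. We may compute it by requiring the projection of $h_\Delta$ to $\Fa_\Delta^\theta$ to lie in a fundamental domain for $\Lambda_\Delta^\theta$. This extra cutoff commutes with all the $\beta_\Omega$ and $S_w$, so it can be carried through Sections \ref{sec truncation} and \ref{sec spectral}, with $Y\in\Fa^\theta\cap\Fa^\Delta$ and $\Fb=\Fa_\Theta^{\tw}\cap\Fa^\Delta$. If $\Lambda_\Delta^\theta$ is given covolume one, $\overline{\tr}$ becomes the trace per unit volume of $\Fa_\Theta^{\tw}$, and \eqref{eq main} holds as written.
\end{rmk}

\section{Application of the spectral expansion}\label{sec applications}

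In this section we are in the coregular case.

\subsection{The local trace formula}

We use the geometric expansion \cite[Theorems 1.2 and 6.5]{BW}. In view of Lemma \ref{lem compare}, it says that $I_Y(f)-J_Y^{\geom}(f)$ is negligible. It also says that, on each lattice of rational $Y$, $J_Y^{\geom}(f)$ is a finite sum of polynomials multiplied by unitary characters. This holds for $f\in C_c^\infty(\tG)$, and for $f\in\mathcal C(\tG)$ if $(M,H_0)$ is tempered. In the latter case $L^2(X,\eta)$ is tempered, because its matrix coefficients are dominated by those of the representation induced from $L^2(H_0\backslash M)$.

By Theorem \ref{thm spectral}, the difference $J_Y^{\geom}(f)-J_Y^{\spec}(f)$ has the same form on each rational lattice. It tends to $0$ along every progression $Y_0+nY_1$ with $Y_0,Y_1$ rational and $d(Y_1)>0$. A sum of polynomials times unitary characters of $\mathbb Z$ that tends to $0$ vanishes identically. Taking $n=0$ proves Theorem \ref{thm LTF}.\qed

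\subsection{The multiplicity formula}

Let $f\in C_c^\infty(\tG)$ be strongly cuspidal. We write $\ch_f$ for its quasi-character, denoted by $\Theta_f$ in \cite{BW}, and $\ch_\tau$ for the character of $\widetilde\pi_\tau$, induced to $\tG$. Choose $\Fz$ to be $\theta$-stable. We need three results of \cite{BW}.
\begin{enumerate}
\item[(a)] $I_Y(f)$ tends to $m_{\geom}(\ch_f)$ as $Y\to\infty$ with $d(Y)>\epsilon_0|Y|$ (Theorem 1.3(1) and the proof of Theorem 7.3).
\item[(b)] For $z\in\Fz^\theta$, the function $z\star f$ is strongly cuspidal (Lemma 2.7).
\item[(c)] There is an expansion over the semistandard Levi subspaces (Proposition 2.10)
$$\ch_f=\sum_{\widetilde L}|\widetilde W^L||\widetilde W^G|^{-1}\int_{E_{\elli}(\widetilde L)}D(\tau)\,\widehat\Theta_f(\widetilde\pi_\tau^\vee)\ch_\tau\,d\tau .$$
Here $\widehat\Theta_f$ is a weighted character of $f$ up to sign, and it is the ordinary character when $\widetilde L=\tG$.
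\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm elliptic}]
Let $J(f)$ be the value of \eqref{eq main} at $Y=0$. By (a), the quasi-polynomial $J_Y^{\spec}(f)$ has a limit, so it is constant. Hence $J(f)=m_{\geom}(\ch_f)$. The function $z\star f$ is still compactly supported and $J$-biinvariant. So (b) gives
\begin{equation}\label{eq measures}
J(z\star f)=m_{\geom}(\ch_{z\star f}),\qquad z\in\Fz^\theta .
\end{equation}

We separate the discrete terms from the continuous ones by the method of Langlands \cite{Lan}. Let $\mathcal U\subset\Spec\Fz$ be a $\theta$-stable compact set of infinitesimal characters of unitary representations, containing the tempered ones and those occurring in the $\Pi^J_{\Theta,\lambda}$. On $\mathcal U$ we have $z^*=\bar z$. By the Stone--Weierstrass theorem, $\Fz^\theta$ is therefore dense in $C(\mathcal U/\theta)$.

By \eqref{eq main}, the left side of \eqref{eq measures} is the integral of $z$ against a complex measure on $\mathcal U/\theta$. A term with $\Fa_\Theta^{\tw}\neq0$ contributes a finite sum of images of bounded densities on positive dimensional tori, under maps with finite fibers. It therefore has no atoms. So the atomic part of the measure is $z\mapsto J_{\disc}(z\star f)$.

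The functional $m_{\geom}$ depends only on the restriction of a quasi-character to a fixed compact open set. On such a set, the $\ch_\tau$ that occur in (c) span a finite dimensional space (proof of \cite[Corollary 2.11]{BW}). We may therefore apply $m_{\geom}$ under the integral sign in (c). Replacing $f$ by $z\star f$ multiplies $\widehat\Theta_f(\widetilde\pi)$ by $z(\pi)$. So the right side of \eqref{eq measures} is also given by a measure, and the terms with $\widetilde L\neq\tG$ have no atoms. Its atomic part is
$$z\mapsto\sum_{\tau\in E_{\elli}(\tG)}D(\tau)\,m_{\geom}(\widetilde\pi_\tau^\vee)\Tr\widetilde\pi_\tau(z\star f).$$

By density the two measures are equal. Comparing their masses at each point proves the theorem.
\end{proof}

Functions supported in the regular elliptic set are strongly cuspidal. So Theorem \ref{thm elliptic} gives, for each infinitesimal character, an identity between finite linear combinations of characters on that set. When $\tG=G$, pairing it with a square-integrable character and using the orthogonality relations of \cite[\S6]{A93} gives \eqref{eq index}.

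\begin{thebibliography}{DHS}
\bibitem[A80]{A80} J. Arthur, \emph{A trace formula for reductive groups II: applications of a truncation operator}, Compositio Math. 40 (1980).
\bibitem[A81]{A81} J. Arthur, \emph{The trace formula in invariant form}, Ann. of Math. 114 (1981).
\bibitem[A82]{A82} J. Arthur, \emph{On a family of distributions obtained from Eisenstein series II: explicit formulas}, Amer. J. Math. 104 (1982).
\bibitem[A91]{A91} J. Arthur, \emph{A local trace formula}, Publ. Math. IH\'ES 73 (1991).
\bibitem[A93]{A93} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).
\bibitem[BO]{BO} Y. Benoist and H. Oh, \emph{Polar decomposition for $p$-adic symmetric spaces}, Int. Math. Res. Not. (2007).
\bibitem[BD]{BD} J. Bernstein, \emph{Le ``centre'' de Bernstein} (written by P. Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
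\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad}, Invent. Math. 214 (2018).
\bibitem[BW]{BW} R. Beuzart-Plessis and C. Wan, \emph{A local twisted trace formula for Whittaker induction of coregular symmetric pairs: the geometric side}, arXiv:2312.10845.
\bibitem[Del]{Del} P. Delorme, \emph{Neighborhoods at infinity and the Plancherel formula for a reductive $p$-adic symmetric space}, Math. Ann. 370 (2018).
\bibitem[DH]{DH} P. Delorme and P. Harinck, \emph{A local relative trace formula for $\mathrm{PGL}(2)$}, Pacific J. Math. 291 (2017).
\bibitem[DHS]{DHS} P. Delorme, P. Harinck and Y. Sakellaridis, \emph{Paley--Wiener theorems for a $p$-adic spherical variety}, Mem. Amer. Math. Soc. 269 (2021), no. 1312.
\bibitem[Dou]{Dou} R. G. Douglas, \emph{Banach algebra techniques in operator theory}, Academic Press, 1972.
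\bibitem[HW]{HW} A. G. Helminck and S. P. Wang, \emph{On rationality properties of involutions of reductive groups}, Adv. Math. 99 (1993).
\bibitem[LW]{LW} J.-P. Labesse and J.-L. Waldspurger, \emph{La formule des traces tordue d'apr\`es le Friday Morning Seminar}, CRM Monograph Series 31, 2013.
\bibitem[Lan]{Lan} R. P. Langlands, \emph{Base change for $\mathrm{GL}(2)$}, Ann. of Math. Studies 96, 1980.
\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{La formule des traces locale tordue}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{Une formule int\'egrale reli\'ee \`a la conjecture locale de Gross--Prasad, 2e partie}, Ast\'erisque 346 (2012).
\end{thebibliography}
\end{document}
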